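\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\SSS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Nonlocal obstacle problems for general operators of order $2s$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study obstacle problems for symmetric L\'evy operators whose Fourier symbol is comparable to $|\xi|^{2s}$. The kernel need not be homogeneous and may be a singular measure. In this generality we prove the quantitative estimate of Figalli, Ros-Oton, and Serra, the regularity of the free boundary near regular points, and the optimal regularity of solutions, both for the critical parabolic problem ($s=\frac12$) and for the elliptic problem with any $s\in(0,1)$. The elliptic result settles the case of general stable operators, left open by Ros-Oton and Weidner. For the parabolic problem with $s>\frac12$, we show that flatness implies regularity for all these operators, but we classify blow-ups only under an additional condition.
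\end{abstract}

\maketitle

\section{Introduction and results}

The optimal stopping of a jump process with generator $\LL$ and payoff $\varphi$ leads to the obstacle problems
\begin{equation}\label{ell}
\min\{-\LL u,\,u-\varphi\}=0\quad\text{in }\R^n
\end{equation}
and
\begin{equation}\label{par}
\min\{\partial_tu-\LL u,\,u-\varphi\}=0\quad\text{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=\varphi.
\end{equation}
The two basic questions are how smooth $u$ is, and what the free boundary $\partial\{u>\varphi\}$ looks like.

For the fractional Laplacian, they were answered in \cite{Sil07,ACS08,CSS08} for \eqref{ell}, and studied in \cite{CF13,BFR18} for \eqref{par}. Caffarelli, Ros-Oton, and Serra \cite{CRS17} treated \eqref{ell} for kernels that are \emph{homogeneous} and \emph{pointwise comparable} to $|y|^{-n-2s}$. For the same kernels, Figalli, Ros-Oton, and Serra \cite{FRS23} found a quantitative estimate for almost-convex solutions. It yields optimal regularity, and it gave the first free boundary theorem in the critical case $s=\frac12$.

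In the elliptic problem, Ros-Oton and Weidner later relaxed the two assumptions one at a time. In \cite{RW24} the kernel is pointwise comparable but not homogeneous. In \cite{RW26} it is homogeneous, with a density in $L^p(\mathbb S^{n-1})$ for some $p>\frac n{2s}$. The case of general stable operators, such as $\sum_i(-\partial_{ii})^s$, is left open there. The obstruction is that blow-ups are classified through a boundary Harnack inequality, which fails for such operators. For \eqref{par} with $s\geq\frac12$, we know of no result on the free boundary beyond the kernels of \cite{FRS23}.

Here we drop both assumptions. We consider
\begin{equation}\label{L}
\LL u(x)=\frac12\int_{\R^n}\bigl(u(x+y)+u(x-y)-2u(x)\bigr)K(dy),
\end{equation}
where $K$ is an even nonnegative measure on $\R^n\setminus\{0\}$ such that
\begin{equation}\label{K}
K(\{|y|>r\})\leq\Lambda r^{-2s},\qquad K(\{y\cdot e>r\})\geq\lambda r^{-2s}\qquad\text{for all }r>0,\ e\in\mathbb S^{n-1}.
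\end{equation}
This says exactly that the symbol $\A(\xi)=\int(1-\cos\xi\cdot y)K(dy)$ is comparable to $|\xi|^{2s}$; see Section~\ref{sec2}. The boundary regularity for \emph{linear} elliptic equations in this class was recently obtained by Grube and Ros-Oton \cite{GR26}.

\subsection{Main result}

We write $z=(x,t)$, $\PP=\partial_t-\LL$, $s_*=\min\{1,2s\}$, and
\[
\Q_r=B_r\times(-r^{2s},r^{2s}),\qquad N_u(r)=\|\nabla u\|_{L^\infty(\Q_r)}+r^{2s-1}\|\partial_tu\|_{L^\infty(\Q_r)},
\]
where the norms are taken over the part of $\Q_r$ in which $u$ is defined. Elliptic solutions are viewed as parabolic solutions that do not depend on $t$. \emph{When $s<\frac12$, only these are considered}; the time-dependent problem is then of a different nature \cite{RT24}.

\begin{defi}\label{def}
Let $\beta\in(s,s_*)$, $\eta\in(0,1)$, and $\mathcal D=B_{1/\eta}\times(-\frac1\eta,\frac1\eta)$. A locally Lipschitz function $u$ on $\R^n\times(-\frac1\eta,\frac1\eta)$ belongs to $\SSS_\beta(\eta)$ if:
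\begin{itemize}
\item $u\geq0$, $\partial_tu\geq0$, and $D^2_{x,t}u\geq-\eta\,{\rm Id}$ in $\mathcal D$, with $0\in\partial\{u>0\}$;
\item for every $\zeta\in\R^{n+1}$,
\begin{equation}\label{eq}
\PP\bigl(u(\cdot+\zeta)-u\bigr)\geq-\eta|\zeta|\qquad\text{in }\{u>0\}\cap\mathcal D\cap(\mathcal D-\zeta);
\end{equation}
\item $N_u(R)\leq R^\beta$ for all $R\geq1$.
\end{itemize}
\end{defi}

Condition \eqref{eq} holds whenever $\PP u\geq f$ in $\mathcal D$, with equality in $\{u>0\}$, and $|\nabla_{x,t}f|\leq\eta$. Thus the hypotheses on $u$ in \cite[Theorem 1.1]{FRS23} imply ours, with $\beta=1-\delta$.

Let $e\in\mathbb S^{n-1}$ and $v\geq0$, with $v=0$ unless $s=\frac12$. We show in Proposition~\ref{prop1D} that there is a unique nondecreasing profile $W$, with $W=0$ on $(-\infty,0]$ and $W(1)=1$, such that $W(x\cdot e+vt)$ solves $\PP w=0$ where it is positive. Set $U(r)=\int_0^rW$. By a \emph{1D solution} we mean a function
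\[
u_\circ(x,t)=\kappa\,U(x\cdot e+vt),\qquad\kappa\geq0.
\]
If $v=0$ then $U(r)\asymp r^{1+s}$. If $K$ is homogeneous then $U$ is a power, and $u_\circ$ is the function in \cite[Theorem 1.1]{FRS23}.

When $s>\frac12$, part of our theorem requires that
\begin{equation}\label{extra}
s\leq\tfrac12+\sigma\qquad\text{or}\qquad|\A(\xi)-\phi(|\xi|^2)|\leq\sigma\,\phi(|\xi|^2)\ \text{ for all }\xi,
\end{equation}
where $\sigma=\sigma(n,\beta,\lambda,\Lambda)>0$ is small and $\phi$ is some special Bernstein function. This means that both $\phi(r)$ and $r/\phi(r)$ are Bernstein functions, as happens for $\phi(r)=r^s$ and for every complete Bernstein function \cite{SSV12}.

\begin{thm}[Quantitative estimate]\label{main}
Let $s\in(0,1)$, $\LL$ as in \eqref{L}-\eqref{K}, $\beta\in(s,s_*)$, and $u\in\SSS_\beta(\eta)$.
\begin{itemize}
\item[(a)] Assume that $s=\frac12$, or that $u$ is independent of $t$, or that $s>\frac12$ and \eqref{extra} holds. Then there is a 1D solution $u_\circ$, with speed $v\leq v_\circ$, such that
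\[
\|u-u_\circ\|_{{\rm Lip}(\Q_1)}\leq\eps(\eta).
\]
\item[(b)] For every $\kappa_\circ>0$ there is $\eps_\circ>0$ with the following property, for which \eqref{extra} is not needed. Suppose that $\eta\leq\eps_\circ$ and $\|u-u_\circ\|_{{\rm Lip}(\Q_1)}\leq\eps_\circ$ for a 1D solution with $\kappa\geq\kappa_\circ$ and $v\leq v_\circ$. Then $\partial\{u>0\}$ is a $C^{1,\tau}$ graph in $\Q_{1/2}$, and
\[
|\nabla u|+|\partial_tu|\leq C\bigl(|x|^s+|t|^s\bigr)\qquad\text{in }\Q_1.
\]
Moreover, at every free boundary point $z_\circ\in\Q_{1/2}$,
\[
C^{-1}U_{z_\circ}(r)\leq\sup_{\Q_r(z_\circ)}u\leq C\,U_{z_\circ}(r)\qquad\text{for }r\in(0,1),
\]
where $U_{z_\circ}$ is the profile given by the spatial normal and, if $s=\frac12$, by the speed of the free boundary at $z_\circ$.
\end{itemize}
The modulus of continuity $\eps(\cdot)$ and the constant $v_\circ$ depend only on $n,s,\beta,\lambda,\Lambda$. The constants $\eps_\circ,\tau,C$ depend also on $\kappa_\circ$.
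\end{thm}

\begin{rem}[On the case $s>\frac12$]\label{rem}
One would like to have (a) without \eqref{extra}, and we have not been able to prove this. What is missing is to exclude global convex solutions whose contact set disappears in finite time; see Section~\ref{sec4}.

For homogeneous, pointwise comparable kernels, (a) is stated in \cite{FRS23} for all $s>\frac12$. We do not recover this statement in full, and we do not use it, because we could not verify one step of its proof. In Case~1 of \cite[Proposition 4.8]{FRS23}, the parabolic blow-down of a convex set is taken to be a cylinder over a cone. This leaves out convex, scale invariant sets such as $\{t\leq-|x|^{2s}\}$. For the fractional Laplacian, such contact sets are ruled out by a different argument in \cite{BFR18}.
\end{rem}

\subsection{Regularity of free boundaries}

From now on $\|\varphi\|_{C^4(\R^n)}\leq C_\circ$. Solutions of \eqref{ell} and \eqref{par} are continuous and solve the problem in the sense of distributions. We assume that they vanish at infinity in the first case, and that they are bounded on bounded time intervals in the second.

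\begin{cor}[Elliptic and critical problems]\label{cor1}
Let $\LL$ be as in \eqref{L}-\eqref{K}. Let $u$ solve \eqref{ell} with $s\in(0,1)$, or \eqref{par} with $s=\frac12$. At each free boundary point $z_\circ$ (with $t_\circ>0$ in the parabolic case), one of the following holds for small $r$:
\begin{itemize}
\item[(i)] $0<c\,U_{z_\circ}(r)\leq\sup_{\Q_r(z_\circ)}(u-\varphi)\leq C\,U_{z_\circ}(r)$;
\item[(ii)] $\sup_{\Q_r(z_\circ)}(u-\varphi)\leq C_\beta\,r^{1+\beta}$ for every $\beta<s_*$.
\end{itemize}
The points satisfying (i) form an open subset of the free boundary, which is locally a $C^{1,\tau}$ graph for some $\tau>0$.
\end{cor}

\begin{cor}[Subcritical problem]\label{cor2}
Let $\LL$ be as in \eqref{L}-\eqref{K}, and let $u$ solve \eqref{par} with $s>\frac12$. At each free boundary point $z_\circ$ with $t_\circ>0$, at least one of the following holds: (i), with a $C^{1,\tau}$ free boundary near $z_\circ$; or (ii); or
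\begin{itemize}
\item[(iii)] for every $\eps>0$ there are arbitrarily small $r>0$ such that
\[
\{u=\varphi\}\cap\Q_r(z_\circ)\subset\{t<t_\circ+\eps r^{2s}\}.
\]
\end{itemize}
If \eqref{extra} holds for some $\beta\in(s,1)$, then either the first alternative holds or $\sup_{\Q_r(z_\circ)}(u-\varphi)\leq Cr^{1+\beta}$.
\end{cor}

\subsection{Optimal regularity estimates}

\begin{cor}\label{cor3}
Let $\LL$ be as in \eqref{L}-\eqref{K}, and let $t_1>0$.
\begin{itemize}
\item If $u$ solves \eqref{ell} and $s\in(0,1)$, then $\|\nabla u\|_{C^s(\R^n)}\leq CC_\circ$.
\item If $u$ solves \eqref{par} and $s=\frac12$, then $\|\nabla_{x,t}u\|_{C^{1/2}(\R^n\times[t_1,\infty))}\leq CC_\circ$.
\item If $u$ solves \eqref{par}, $s>\frac12$, and \eqref{extra} holds for some $\beta\in(s,1)$, then $\|\nabla u(\cdot,t)\|_{C^s(\R^n)}\leq CC_\circ$ for $t\geq t_1$.
\end{itemize}
The constant $C$ depends only on $n,s,\lambda,\Lambda$ and, where they appear, on $t_1$ and $\beta$.
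\end{cor}

\subsection{The method}

We use no boundary Harnack inequality. Instead, we study the cone $\CC$ of directions in which a global convex solution is nondecreasing. Suppose that the derivative in a direction $\zeta\in\CC$ survives in a blow-down. Then all nearby derivatives are almost positive at large scales, hence positive, and $\zeta$ is interior to $\CC$. So the blow-down is constant along every direction of $\partial\CC$, which forces $\CC$ to be a half-space. The same principle, applied at small scales, gives the $C^{1,\tau}$ regularity of the free boundary.

Several ingredients come from earlier work. The blow-down and the final iteration follow \cite{CRS17,FRS23}. Enlarging a cone of monotonicity is a classical idea of Caffarelli; see \cite{CS05}. The principle that almost positive solutions are positive is used in \cite[Lemma 6.2]{CRS17} and, with bumps adapted to degenerate kernels, in \cite{RW26}. The main new point is that this principle alone classifies blow-ups.

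\subsection{Organization of the paper}

Section~\ref{sec2} contains the linear theory and the positivity principle. The 1D profiles are studied in Section~\ref{sec3}, and blow-ups are classified in Section~\ref{sec4}. Theorem~\ref{main} is proved in Section~\ref{sec5}, and the corollaries in Section~\ref{sec6}.

\section{A positivity principle}\label{sec2}

The class \eqref{K} is invariant under the rescaling $K\mapsto r^{2s}K(r\,\cdot)$. For $0\leq\gamma<2s$ and some $M=M(s,\lambda,\Lambda)$, it follows from \eqref{K} that
\begin{equation}\label{facts}
\begin{gathered}
\int_{B_r}|y|^2K(dy)\leq Cr^{2-2s},\qquad\int_{B_r^c}|y|^\gamma K(dy)\leq Cr^{\gamma-2s},\\
K\bigl(\{y\cdot e>r\}\cap B_{Mr}\bigr)\geq\tfrac\lambda2r^{-2s}.
\end{gathered}
\end{equation}
These bounds give $\A(\xi)\asymp|\xi|^{2s}$. Conversely, if $\A(\xi)\asymp|\xi|^{2s}$, averaging $\A$ over $B_{1/r}$ gives the first condition in \eqref{K}. The second one follows by taking $\delta$ small in
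\[
c\leq r^{2s}\A(e/r)\leq C\delta^{2-2s}+2r^{2s}K(\{|y\cdot e|>\delta r\}).
\]

We call $w$ \emph{admissible} if $|w|\leq C(1+|x|)^\gamma$ for some $\gamma<2s$, locally uniformly in $t$. All equations are understood in the sense of distributions.

\begin{lem}[Stability]\label{stab}
Let $\LL_k$ satisfy \eqref{L}-\eqref{K} with exponents $s_k\to s\in(0,1)$. Along a subsequence, the kernels converge vaguely to that of an operator $\LL$ as in \eqref{L}-\eqref{K}. If $w_k\to w$ weakly-$*$ in $L^\infty_{\rm loc}$ and $|w_k|\leq C(1+|x|)^\gamma$ with $\gamma<2s$, then $\PP_kw_k\to\PP w$ in the sense of distributions.
\end{lem}

\begin{proof}
By \eqref{facts}, the measures $\min\{|y|^2,|y|^\gamma\}K_k$ are bounded and tight in $\R^n\setminus\{0\}$, and \eqref{K} passes to the limit. Testing $\PP_kw_k$ amounts to evaluating $\PP_k$ at one point on a fixed mollification of $w_k$. These mollifications converge in $C^2_{\rm loc}$ and have a common growth bound.
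\end{proof}

\begin{lem}[Maximum principles]\label{MP}
Let $w$ be admissible.
\begin{itemize}
\item[(i)] If $w$ is continuous in $\R^n\times[t_1,t_2]$, $w(\cdot,t_1)\geq0$, and $\PP w\geq0$ in $\{w<0\}\cap\{t_1<t<t_2\}$, then $w\geq0$.
\item[(ii)] Let $w\geq0$ be continuous in an open set $\Omega$. Suppose that $w(z_0)=0$ for some $z_0\in\Omega$, and that $\PP w\geq0$ near $z_0$. Then $K$ gives no mass to $\{y:(x_0+y,t_0)\in\Omega\cap\{w>0\}\}$.
\item[(iii)] If in addition $\PP w\geq0$ in $\Omega$, then $w(\cdot,t_0)=0$ in every open half-space $H$ with $H\times\{t_0\}\subset\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Add to $w$ a small multiple of $(1+|x|^2)^{\gamma'/2}+C(t-t_1)+(t_2-t)^{-1}$, with $\gamma<\gamma'<2s$. The sum is a strict supersolution where it is negative. If it had a negative minimum, so would its mollification, at a nearby point, which is impossible.

(ii) Let $\psi\in C_c(\Omega)$ with $0\leq\psi\leq w$, let $w_\eps$ be a mollification of $w$, and let $\chi=|z-z_0|^2/(1+|z-z_0|^2)$. For fixed $\delta>0$, the minimum points of $w_\eps+\delta\chi$ tend to $z_0$, and the minimum values tend to $0$. Evaluating the equation at these points and letting $\eps\to0$ gives $\int_{B_r^c}\psi(x_0+y,t_0)K(dy)\leq C\delta$ for every $r>0$. Now let $\delta\to0$.

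(iii) By (ii) and \eqref{K}, the function $w(\cdot,t_0)$ has a zero in $H$. If it is not identically zero there, it is positive in some ball $B\Subset H$ and vanishes at some $x_1\in\partial B$. By \eqref{facts} with $r$ small, $K(B-x_1)>0$. This contradicts (ii).
\end{proof}

The next estimate is of a standard type; see \cite{FR24} for the elliptic case. We include a proof for completeness.

\begin{lem}[Interior regularity]\label{int}
Let $\gamma<2s$ and $0<\alpha<s_*$. If $|w|\leq(1+|x|)^\gamma$ in $\R^n\times(-1,1)$ and $|\PP w|\leq1$ in $\Q_1$, then
\[
|w(x,t)-w(x',t')|\leq C\bigl(|x-x'|^\alpha+|t-t'|^{\alpha/2s}\bigr)\qquad\text{in }\Q_{1/2}.
\]
In particular, if $\PP w=0$ in $\R^{n+1}$ and $\|w\|_{L^\infty(\Q_R)}=O(R^\gamma)$ with $\gamma<s_*$, then $w$ is constant.
\end{lem}

\begin{proof}
After cutting off $w$ outside $B_2$ and mollifying, we may assume that $w$ is smooth and bounded. The heat kernel $p_t$, defined by $\hat p_t=e^{-t\A}$, satisfies $\|D^jp_t\|_{L^1}\leq Ct^{-j/2s}$ for $j\leq2$. Indeed, by scaling we may take $t=1$. Then $p_1$ is the convolution of a probability measure with the heat kernel of $K\chi_{B_1}$, whose Fourier transform is bounded in the Schwartz class by \eqref{facts}.

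Take $\psi\in C_c^\infty(\Q_1)$ with $\psi=1$ in $\Q_{3/4}$, and recover $\psi w$ by Duhamel's formula from
\[
\PP(\psi w)=\psi\,\PP w+w\,\partial_t\psi-[\LL,\psi]w.
\]
The commutator is antisymmetric, and
\[
\|[\LL,\psi]q\|_{L^1}\leq C\|q\|_{L^1}+C\int\min\{1,|y|\}\,\|q(\cdot+y)-q\|_{L^1}K(dy).
\]
Choose $\theta\in(0,1]$ with $2s-1<\theta<2s-\alpha$. For $q=p_t(\cdot+\xi)-p_t$ and $t\leq2$, the right hand side is at most $C|\xi|^\alpha t^{-(\alpha+\theta)/2s}$, which is integrable in $t$. This proves the estimate in $x$ in $\Q_{3/4}$.

Next, the mollification $w_\eps$ of $w$ in space satisfies $|w_\eps-w|\leq C\eps^\alpha$ and $|\partial_tw_\eps|\leq C+|\LL w_\eps|\leq C\eps^{\alpha-2s}$ in $\Q_{1/2}$. Taking $\eps^{2s}$ comparable to $|t-t'|$ gives the estimate in $t$. The last assertion follows by scaling, with $\alpha>\gamma$.
\end{proof}

We come to the main tool of the paper. Given $A\geq1$, $x_1\in B_A$, and $e\in\mathbb S^{n-1}$, we write
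\[
I=(-1/A,1/A),\qquad H=\{x:(x-x_1)\cdot e>-1/A\}.
\]

\begin{prop}[Positivity]\label{pos}
Given $\gamma<2s$ and $A\geq1$, there is $\eps>0$, depending only on $\gamma,A,n,s,\lambda,\Lambda$, such that the following holds. Let $w\in C(\R^n\times I)$ satisfy $|w|\leq A(1+|x|)^\gamma$ and $w(x_1,0)\geq1/A$. Assume that, within $B_{1/\eps}\times I$,
\[
w\geq-\eps,\qquad\PP w\geq-\eps\ \text{ in }\{w<0\},\qquad|\PP w|\leq\eps\ \text{ in }H\times I.
\]
Then $w\geq0$ in $\Q_\eps$.
\end{prop}

\begin{proof}
Suppose that $w_k$ are counterexamples with $\eps_k\to0$. Up to a subsequence, the operators, the points $x_1$, and the directions $e$ converge. Also, $w_k\to w\geq0$ weakly-$*$ and, by Lemma~\ref{int}, locally uniformly in $H\times I$. There $\PP w=0$. Since $w(x_1,0)>0$, Lemma~\ref{MP}(iii) gives $w(\cdot,0)>0$ in $H$.

Let $r=A+5$, and let $\psi\in C_c^\infty(H\setminus\overline{B_2})$ be nonnegative, and equal to a positive constant on $\{x\cdot e\geq r-2\}\cap B_{Mr+2}$. By \eqref{facts}, $\LL_k\psi\geq c>0$ in $B_2$ for all $k$. After multiplying $\psi$ by a small constant, there is $\rho\in(0,1/A)$ such that $w_k\geq\psi$ on ${\rm supp}\,\psi\times[-\rho,\rho]$ for large $k$.

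Let $0\leq\chi\leq1$ be smooth, with $\chi=0$ in $B_1\times(-\frac\rho2,\frac\rho2)$ and $\chi=1$ outside $B_2\times(-\rho,\rho)$. In $\R^n\times[-\rho,\rho]$, consider
\[
g=\max\{w_k,-\eps_k\}-\psi+\eps_k\chi.
\]
The set $\{g<0\}$ is contained in $\{w_k<0\}\cap(B_2\times(-\rho,\rho))$. The truncation changes $w_k$ only outside $B_{1/\eps_k}$. Hence, in this set,
\[
\PP g\geq c-C\eps_k-C\eps_k^{2s-\gamma}>0
\]
for large $k$. By Lemma~\ref{MP}(i) we get $g\geq0$. Thus $w_k\geq0$ in $B_1\times(-\frac\rho2,\frac\rho2)$, a contradiction.
\end{proof}

We will apply this to derivatives, which are not known to be continuous a priori.

\begin{cor}\label{pos2}
Given $\gamma<2s$ and $A\geq1$, there is $\eps>0$ such that the following holds. Let $u\geq0$ be locally Lipschitz in $\R^n\times I$, and let $w=\partial_\zeta u$ satisfy $|w|\leq A(1+|x|)^\gamma$. Assume that, within $B_{1/\eps}\times I$, we have $w\geq-\eps$, $u>0$ in $H\times I$, and
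\[
\PP\bigl(u(\cdot+\delta\zeta)-u\bigr)\geq-\eps|\delta|\quad\text{in }\{u>0\},\qquad\text{for all small }\delta\in\R.
\]
If $w(x_1,0)\geq1/A$, then $w\geq0$ in $\Q_\eps$.
\end{cor}

\begin{proof}
Let $w_\delta=(u(\cdot+\delta\zeta)-u)/\delta$, with $\delta>0$. Using both signs of $\delta$, we see that $|\PP w_\delta|\leq\eps$ on any given compact subset of $\{u>0\}\cap(B_{1/\eps}\times I)$ when $\delta$ is small. By Lemma~\ref{int}, $w$ is continuous in this open set and $w_\delta\to w$ there. Moreover, $w_\delta$ is an average of $w$ along segments, and $\{w_\delta<0\}\subset\{u>0\}$. Hence Proposition~\ref{pos}, with $2A$ in place of $A$, applies to $w_\delta$ for all small $\delta$, provided $\eps$ is half of the constant given there.
\end{proof}

The same argument shows that any $u\in\SSS_\beta(\eta)$ is $C^1$ in $\{u>0\}\cap\mathcal D$, and that $|\PP\partial_\zeta u|\leq\eta|\zeta|$ there.

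\section{One-dimensional solutions}\label{sec3}

The profile $W$ is the renewal function of fluctuation theory \cite{Sil80}. For $v=0$ its two-sided bounds are known; see \cite{RW24,GR26}. We need them also for $v>0$. We derive them from a monotone quantity, in the spirit of the Hamiltonian identities of \cite{CaS14,BS18}.

\begin{prop}\label{prop1D}
Let $e\in\mathbb S^{n-1}$ and $v\geq0$, with $v=0$ unless $s=\frac12$. There is a unique nondecreasing admissible function $W$, with $W=0$ on $(-\infty,0]$ and $W(1)=1$, such that $\PP\,W(x\cdot e+vt)=0$ in $\{x\cdot e+vt>0\}$. It is continuous, it depends continuously on $(\LL,e,v)$, and
\begin{equation}\label{Wgrowth}
cR^s\leq\frac{W(Rr)}{W(r)}\leq CR^{\beta_\circ}\qquad\text{for all }r>0,\ R\geq1.
\end{equation}
Here $\beta_\circ=s$ if $v=0$, and $\beta_\circ<1$ in general. The constants are uniform for bounded $v$.

If $s=\frac12$ and $W(R)=O(R^\beta)$ at infinity for some $\beta<1$, then $v\leq v_\circ(\beta,\lambda,\Lambda)$.
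\end{prop}

\begin{proof}
Let $k(r)=K(\{y\cdot e>r\})$, so that $\lambda\leq r^{2s}k(r)\leq\Lambda$. On functions of one variable, $\LL$ acts as
\[
Lf(x)=\int_0^\infty\bigl(f'(x+y)-f'(x-y)\bigr)k(y)\,dy,
\]
and the equation is $vW'=LW$. We set $J(r)=\int_r^\infty y^{-1-2s}W(y)\,dy$, and note that $W(r)\leq2s\,r^{2s}J(r)$.

\smallskip\noindent\emph{Step 1: doubling.}
Let $W\geq0$ be nondecreasing and solve the equation in $(0,R_0)$, and let $r<R_0$. Write $W=\min\{W,W(r)\}+(W-W(r))_+$. In $(0,r)$ we have $L(W-W(r))_+\geq\lambda\int_r^\infty y^{-2s}dW(y)$. Testing the equation with a bump at scale $r$ supported in $(0,r)$, and integrating by parts, we find
\begin{equation}\label{J}
J(r)\leq C_1r^{-2s}W(r)=-C_1rJ'(r),\qquad C_1=C(1+v).
\end{equation}
Thus $r^{1/C_1}J(r)$ is nonincreasing, and $W(Rr)\leq CR^{2s-1/C_1}W(r)$ whenever $R\geq1$ and $Rr\leq R_0$.

\smallskip\noindent\emph{Step 2: existence and continuity.}
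Let $W_R(x)$ be the probability that the L\'evy process with generator $L-v\partial_x$, started at $x$, leaves $(0,R)$ to the right. It is nondecreasing. Its mollifications have the mean value property in slightly smaller intervals, so by Dynkin's formula $W_R$ solves the equation in $(0,R)$. By Step~1 and Lemmas~\ref{stab} and~\ref{int}, a subsequence of $W_R/W_R(1)$ converges to a solution $W$ as $R\to\infty$.

Any solution $W$ is continuous in $(0,\infty)$, by Lemma~\ref{int}. If $W(0^+)>0$, then letting $r\to0$ in $W(r\,\cdot)$ shows that $\chi_{(0,\infty)}$ solves the equation for a limiting kernel. This is false, since $L\chi_{(0,\infty)}=-k<0$ in $(0,\infty)$. So $W$ is continuous in $\R$.

\smallskip\noindent\emph{Step 3: a monotone quantity.}
Let $f$ be the mollification of $W$ at scale $\eps$, and define
\[
\mathcal H(x)=\iint_{a<x<b}k(b-a)f'(a)f'(b)\,da\,db=\int_0^\infty k(y)\int_{x-y}^xf'(a)f'(a+y)\,da\,dy.
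\]
Differentiating gives $\mathcal H'=f'\,Lf=v(f')^2\geq0$ in $(\eps,\infty)$.

Given $\rho>0$, choose $x\in(\eps,\rho)$ with $f(x)=\frac12f(\rho)$. Keeping only $0<a<x<b<\rho$, we get
\[
\mathcal H(\rho)\geq\mathcal H(x)\geq\tfrac\lambda4\rho^{-2s}W(\rho)^2-o(1)\qquad\text{as }\eps\to0.
\]
For an upper bound, we average over $x\in(1,2)$:
\[
\mathcal H(1)\leq\Lambda\iint_{a<b,\ 1<b<3}(b-a)^{1-2s}\,df(a)\,df(b)+Cf(2)\int_3^\infty b^{-2s}df(b)\leq CJ(1)^2+o(1).
\]
For $s\leq\frac12$ the last inequality is immediate, with $C$ independent of $v$. For $s>\frac12$ we use that $[W]_{C^\alpha([1/2,4])}\leq CJ(1)$ for some $\alpha>2s-1$, by Lemma~\ref{int} and Step~1. Rescaling, we conclude that
\begin{equation}\label{Ham}
\rho^{-s}W(\rho)\leq Cr^sJ(r)\qquad\text{for }0<\rho\leq r,
\end{equation}
with $C$ independent of $v$. If $v=0$ then $\mathcal H$ is constant in $(\eps,\infty)$, so \eqref{Ham} holds for all $\rho,r>0$. Together with Step~1, this proves \eqref{Wgrowth}.

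\smallskip\noindent\emph{Step 4: the speed.}
Let $s=\frac12$ and $W(R)=O(R^\beta)$. Rescaling at a radius where $R^{-\beta}W(R)$ is at least half of its supremum over $[1,\infty)$, we may assume that $W(R)\leq2R^\beta$ for $R\geq1$. By \eqref{Ham}, $W(\rho)\leq\frac12$ for some $\rho=\rho(\beta,\lambda,\Lambda)$. Take $0\leq\psi\in C_c^\infty((0,2))$ with $\psi=1$ on $[\rho,1]$. Then $\frac v2\leq v\int\psi\,dW=\int W\,L\psi\leq C$.

\smallskip\noindent\emph{Step 5: uniqueness.}
Let $W_1,W_2$ be two solutions and $h=W_1+W_2$. Let $m_1$ and $m_2$ be the infimum and the supremum of $W_1/h$ over $(0,\infty)$, and suppose that $m_1<m_2$. Then $w=(W_1-m_1h)/(m_2-m_1)$ satisfies $0\leq w\leq h$. Along a sequence $R\to\infty$, one of the functions $w$ and $h-w$, call it $g$, satisfies $g(R)\geq\frac12h(R)$.

By Step~1, Proposition~\ref{pos} applies to $(g-\delta h)(R(x\cdot e+vt))/h(R)$, with $\delta>0$ small and independent of $R$. Hence $g\geq\delta h$ in $(0,\eps R)$, and so everywhere. This contradicts the definition of $m_1$ or of $m_2$. Therefore $W_1=W_2$. The continuous dependence follows from uniqueness, \eqref{Wgrowth}, and Lemmas~\ref{stab} and~\ref{int}.
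\end{proof}

If $K$ is homogeneous, uniqueness gives $W(Rr)=W(R)W(r)$, so $W$ is a power. Its exponent is $s$ when $v=0$, and $\frac12+\frac1\pi\arctan(v/\A(e))$ when $s=\frac12$; see \cite[Lemma 4.4]{FRS23}.

\section{Classification of blow-ups}\label{sec4}

A \emph{global solution} is a function on $\R^{n+1}$ that satisfies Definition~\ref{def} with $\eta=0$ and $\mathcal D=\R^{n+1}$, except that we only ask $u(0)=0$ instead of $0\in\partial\{u>0\}$. In particular, it is convex.

Consider a sequence $u_k\in\SSS_\beta(\eta_k)$ with $\eta_k\to0$, or a sequence of global solutions. By Lemma~\ref{stab}, a subsequence converges locally uniformly to a global solution $u$, for a limiting operator. Since $u_k+\eta_k|z|^2$ is convex, the gradients converge locally uniformly in every open set where $u$ is $C^1$. In particular, if $N_{u_k}(r)\geq c>0$ then $u\not\equiv0$ in $\Q_{2r}$.

Given a global solution $u\not\equiv0$, choose $R_k\uparrow\infty$ such that $R_k^{-\beta}N_u(R_k)\geq\frac12\sup_{R\geq R_k}R^{-\beta}N_u(R)$, and set
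\begin{equation}\label{bd}
u_k(x,t)=\frac{u(R_kx,R_k^{2s}t)}{2R_kN_u(R_k)}.
\end{equation}
These are global solutions with $N_{u_k}(1)=\frac12$. Any limit $u_\infty$ is called a \emph{blow-down} of $u$. By convexity, $\sup_{\Q_2}u_\infty\geq c>0$.

\begin{lem}\label{basic}
Let $u$ be a global solution.
\begin{itemize}
\item[(i)] If $\partial_tu=0$ in a strip $\R^n\times(t_1,t_2)$, then $\partial_tu\equiv0$. In particular, $u(\cdot,0)\equiv0$ implies $u\equiv0$.
\item[(ii)] If $\partial_tu=0$ in $\Q_r$ and $u\not\equiv0$ in $\Q_r$, then $\partial_tu\equiv0$.
\item[(iii)] If $\PP(u(\cdot+\zeta)-u)\geq0$ outside a hyperplane $\Gamma\subset\R^{n+1}$ for every $\zeta$, then $u\equiv0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By convexity, $\partial_tu=0$ for $t<t_2$. For $\delta>0$, the function $u(x,t-\delta)-u(x,t)$ is nonpositive, vanishes for $t<t_2$, and is a supersolution where it is negative. By Lemma~\ref{MP}(i), it vanishes identically. If $u(\cdot,0)\equiv0$, then $u=0$ for $t\leq0$ by monotonicity.

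(ii) The function $\partial_tu\geq0$ solves $\PP w=0$ in $\Omega=\{u>0\}$. For all $t$ in some interval, it vanishes at a point of the slice of $\Omega$ at time $t$. This slice is the complement of a closed convex set, hence a union of open half-spaces. By Lemma~\ref{MP}(iii), $\partial_tu=0$ in a strip, and (i) applies.

(iii) Let $w=u(\cdot+\zeta)-u$, and let $\psi\geq0$ be a test function. Let $\psi_\eps$ be the product of $\psi$ with a standard cutoff that equals $1$ near $\Gamma$ and is supported within distance $\eps$ of $\Gamma$. Then $\|\psi_\eps\|_{L^1}\leq C\eps$ and $\|\nabla\psi_\eps\|_{L^1}\leq C$. Since $w$ is locally Lipschitz, symmetrizing the integral over $|y|<1$ gives
\[
|\langle\PP w,\psi_\eps\rangle|\leq C\eps+C\int_{B_1}|y|\min\{|y|,\eps\}\,K(dy)\longrightarrow0.
\]
So $\PP w\geq0$ in $\R^{n+1}$. Using also $-\zeta$, we get $\PP w=0$, and $w$ is constant by Lemma~\ref{int}. Hence $u$ is affine. As $u\geq u(0)=0$, it vanishes.
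\end{proof}

\subsection{The critical and the elliptic case}

\begin{prop}\label{class}
Let $u\not\equiv0$ be a global solution. Assume that $s=\frac12$ or that $u$ is independent of $t$. Then
\[
u(x,t)=\kappa\,U(x\cdot e+vt-b)
\]
for some $\kappa>0$, $b\geq0$, $e\in\mathbb S^{n-1}$, and $0\leq v\leq v_\circ$.
\end{prop}

\begin{proof}
Consider the closed convex cone
\[
\CC=\{\zeta\in\R^{n+1}:\partial_\zeta u\geq0\text{ a.e.}\}\neq\R^{n+1}.
\]
Let $u_k\to u_\infty$ be as in \eqref{bd}. In both cases $u_k(z)$ is a multiple of $u(R_kz)$, so each $u_k$ has the same cone $\CC$.

\smallskip\noindent\emph{Step 1: $\CC$ has nonempty interior.}
By convexity, $\zeta\in\CC$ if and only if $u(-r\zeta)=0$ for all $r>0$. Therefore the closed sets $\{u_k=0\}$ decrease to $-\CC$. If $\CC$ were contained in a hyperplane $\Gamma$, every compact set disjoint from $\Gamma$ would lie in $\{u_k>0\}$ for large $k$. Then Lemma~\ref{basic}(iii) would give $u_\infty\equiv0$, which is false.

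\smallskip\noindent\emph{Step 2: if $\zeta\in\partial\CC$ and $u_\infty(x_1,0)>0$, then $\partial_\zeta u_\infty(x_1,0)=0$.}
Suppose not. Then $\partial_\zeta u_\infty(x_1,0)>0$. Let $e$ be the direction of $\nabla u_\infty(x_1,0)$, which is nonzero because $u_\infty(0)=0$. Since $u_\infty$ lies above its tangent plane at $(x_1,0)$, we can fix $A$ so large that
\[
u_\infty\geq c>0\ \text{ in }H\times I,\qquad\partial_\zeta u_\infty(x_1,0)\geq3/A,
\]
and $|\partial_{\zeta'}u_k|\leq A(1+|x|)^\beta$ in $\R^n\times I$ whenever $|\zeta'-\zeta|\leq1$.

Let $\eps$ be given by Corollary~\ref{pos2}. If $|\zeta'-\zeta|\leq\delta$, with $\delta$ small and independent of $k$, then
\[
\partial_{\zeta'}u_k\geq\partial_\zeta u_k-C\delta\eps^{-\beta}\geq-\eps\qquad\text{in }B_{1/\eps}\times I.
\]
For large $k$ we also have $\partial_{\zeta'}u_k(x_1,0)\geq1/A$, and $u_k>0$ in $(H\cap B_{1/\eps})\times I$. The corollary gives $\partial_{\zeta'}u_k\geq0$ in $\Q_\eps$, that is, $\partial_{\zeta'}u\geq0$ in $\Q_{\eps R_k}$. Letting $k\to\infty$, we obtain $\zeta'\in\CC$. So $\zeta$ is an interior point of $\CC$, a contradiction.

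\smallskip\noindent\emph{Step 3: conclusion.}
By Lemma~\ref{basic}(i), there is $x_1$ with $u_\infty(x_1,0)>0$. By Step~2, $\partial\CC$ is orthogonal to the nonzero vector $\nabla_{x,t}u_\infty(x_1,0)$. A proper closed cone with nonempty interior, whose boundary lies in a hyperplane, is a half-space. Hence $u$ is a convex nondecreasing function of a single linear form.

This form is not a multiple of $t$, by Lemma~\ref{basic}(i). So $u=f(x\cdot e+vt)$, and $v\geq0$ because $\partial_tu\geq0$. If $\{f=0\}=(-\infty,b]$, then $f'(b+\cdot)$ is a multiple of $W$ by Proposition~\ref{prop1D}, which also gives $v\leq v_\circ$.
\end{proof}

\subsection{The subcritical case}

Let us call a global solution $u\not\equiv0$ an \emph{extinction solution} if $\PP\nabla_{x,t}u=0$ in the whole of $\{t>0\}$.

\begin{lem}\label{ext}
Let $s>\frac12$, and let $u$ be a global solution with $\partial_tu\not\equiv0$. Then $u(0,t)\geq ct>0$ for large $t$, and $\{u=0\}\subset\{t\leq C(1+|x|)\}$. Every blow-down of $u$ is an extinction solution.
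\end{lem}

\begin{proof}
A convex function that vanishes on the $t$-axis is independent of $t$. Hence $u(0,t_1)>0$ for some $t_1>0$. The tangent plane at $(0,t_1)$ has positive slope in $t$, which gives the first two claims. Since $2s>1$, the functions \eqref{bd} are then positive on each compact subset of $\{t>0\}$ for large $k$.
\end{proof}

The next lemma adapts the idea of \cite[Lemma 3.3]{BFR18}, without the extension problem.

\begin{lem}\label{noext}
There are no extinction solutions if $s=\frac12$, or if $s>\frac12$ and $\A(\xi)=\phi(|\xi|^2)$ with $\phi$ a special Bernstein function.
\end{lem}

\begin{proof}
Let $u$ be an extinction solution. If $s=\frac12$, or if $\partial_tu\equiv0$, then by Proposition~\ref{class} the function $W(x\cdot e+vt-b)$ solves $\PP w=0$ in $\{t>0\}$. This contradicts Lemma~\ref{MP}(iii). So we assume that $s>\frac12$ and $\partial_tu\not\equiv0$.

Let $\mathcal M$ be the operator with symbol $-|\xi|^2/\phi(|\xi|^2)$. Since $\phi$ is special, $\mathcal M$ is of the form \eqref{L}-\eqref{K} with $1-s$ in place of $s$, and $\mathcal M\LL=-\Delta$. Let $g$ and $\theta$ be the values at $t=2$ of $u*\varrho$ and $\partial_tu*\varrho$, where $\varrho$ is an even mollifier supported in $\Q_1$. Then $g$ is convex, $g\geq u(\cdot,0)$, $\theta\geq0$, and $\LL\nabla g=\nabla\theta$. Also, $\theta$ and its derivatives are $O(|x|^{\beta+1-2s})$ at infinity, and $\beta+1-2s<2-2s$.

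Both symbols are smooth away from the origin. Testing with functions whose Fourier transform lies in $C_c^\infty(\R^n\setminus\{0\})$, we see that $\mathcal M\theta+\Delta g$ is a polynomial. Its integral against $R^{-n}\psi(x/R)$ is $O(R^{\beta-1})$ for every $\psi\in C_c^\infty(\R^n)$. Hence $\mathcal M\theta=-\Delta g$. If $q_t$ is the heat kernel of $\mathcal M$, it follows that
\[
\int_0^T(q_t*\Delta g)(0)\,dt=\theta(0)-(q_T*\theta)(0)\leq\theta(0)\qquad\text{for all }T>0.
\]
By Fourier inversion, $q_t\geq cR^{-n}$ in $B_{cR}$, where $R^{2-2s}=t$. Since $\Delta g\geq0$, the convergence of the integral gives $\int_{B_R}\Delta g=o(R^{n+2s-2})$. The spherical means of $g$ are therefore $o(R^{2s})$. As $g$ is convex and nonnegative, $u(x,0)\leq g(x)=o(|x|^{2s})$.

On the other hand, $RN_u(R)\geq u(0,R^{2s})\geq cR^{2s}$ for large $R$, by Lemma~\ref{ext}. So every blow-down of $u$ vanishes at $t=0$, which contradicts Lemma~\ref{basic}(i).
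\end{proof}

\begin{prop}\label{class2}
Given $\beta<1$, there is $\sigma=\sigma(n,\beta,\lambda,\Lambda)>0$ such that, if $s\in(\frac12,\beta)$ and \eqref{extra} holds, then every global solution is independent of $t$.
\end{prop}

\begin{proof}
Condition \eqref{extra} is preserved under rescalings and limits, since Bernstein functions are closed under pointwise limits. If the statement fails, Lemma~\ref{ext} gives extinction solutions $u_k$ with $\sup_{\Q_2}u_k\geq c$, for operators that satisfy \eqref{extra} with $\sigma_k\to0$. By Lemma~\ref{stab}, a subsequence converges to an extinction solution for an operator as in Lemma~\ref{noext}. This is impossible.
\end{proof}

\section{Proof of the main result}\label{sec5}

In this section, $\ell(z)=x\cdot e+vt$.

\begin{lem}\label{limit}
Let $u_k\in\SSS_\beta(\eta_k)$, with $\eta_k\to0$, converge to a global solution $u\not\equiv0$. Assume that $s=\frac12$ or $\partial_tu\equiv0$. Then there are $\kappa>0$, $e$, and $v\leq v_\circ$ such that, for every $\eps>0$ and all large $k$,
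\begin{align}
\|u_k-\kappa U_k(\ell)\|_{{\rm Lip}(\Q_{1/\eps})}&\leq\eps,\label{close}\\
|\nabla_{x,t}u_k-(e,v)\,\partial_eu_k|&\leq\eps\,\partial_eu_k\qquad\text{a.e. in }\Q_{1/\eps},\label{cone}
\end{align}
where $U_k$ is the profile associated with $(\LL_k,e,v)$.
\end{lem}

\begin{proof}
By Proposition~\ref{class}, $u=\kappa U(\ell-b)$. This function is $C^1$, so the gradients converge locally uniformly.

If $\ell(\zeta)>0$, then $\partial_\zeta u\geq0$, with strict inequality in $\{\ell>b\}$. Applying Corollary~\ref{pos2} around each point of $\Q_{1/\eps}$, we get $\partial_\zeta u_k\geq0$ in $\Q_{1/\eps}$ for large $k$. The directions $\zeta=\eps'(e,0)\pm(\zeta_i-\ell(\zeta_i)(e,0))$, where $\zeta_i$ runs over the coordinate vectors and $\eps'>0$ is small, give \eqref{cone}.

Since $0\in\partial\{u_k>0\}$, it follows that $u_k>0$ in a fixed truncated open cone with vertex at the origin. Hence $\PP\,W(\ell-b)=0$ in this cone, as well as in $\{\ell>b\}$. If $b>0$, this contradicts Lemma~\ref{MP}(iii). So $b=0$, and \eqref{close} follows because $U_k\to U$ in $C^1_{\rm loc}$.
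\end{proof}

By compactness and Lemma~\ref{basic}(ii), we deduce a uniform version.

\begin{cor}\label{unif}
Given $\beta$, $c>0$, and $\eps>0$, there is $\eta>0$ such that the following holds. Let $u\in\SSS_\beta(\eta)$ and $r\in\{\frac12,1\}$. Assume that $N_u(r)\geq c$ and, if $s>\frac12$, that $\partial_tu\leq\eta$ in $\Q_{2r}$. Then $u$ satisfies \eqref{close} and \eqref{cone} for some $\kappa$, $e$, and $v\leq v_\circ$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Otherwise there are $u_k\in\SSS_\beta(\eta_k)$, with $\eta_k\to0$, that stay at a fixed distance from all 1D solutions with $v\leq v_\circ$. Let $u$ be a limit. If $u\equiv0$, then $u_k\to0$ in ${\rm Lip}(\Q_1)$, and $0$ is a 1D solution. If $u\not\equiv0$, then Lemma~\ref{limit} applies, thanks to Proposition~\ref{class2} in the case \eqref{extra}. Both cases give a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
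We denote by $o(1)$ quantities that tend to zero with $\eps_\circ$.

\smallskip\noindent\emph{Step 1: Lipschitz regularity.}
Corollary~\ref{unif} applies to $u$ with $r=\frac12$. Thus \eqref{close} and \eqref{cone} hold in $\Q_{10}$ with error $o(1)$. Setting $h=\partial_eu$, we have
\begin{equation}\label{lip}
|\nabla_{x,t}u|\leq C_1h,\qquad\partial_tu\leq(v+o(1))\,h\qquad\text{in }\Q_{10}.
\end{equation}
Moreover, the free boundary is a Lipschitz graph in the direction $e$, with slope $o(1)$ relative to $\{\ell=0\}$.

Take any free boundary point in $\Q_2$, move it to the origin, and write $N=N_u$. Then $N(1)\geq c$, and $N(R)\leq CR^\beta$ for $R\geq1$. Let $\beta_\circ$ be the exponent in \eqref{Wgrowth} for speeds up to $v_\circ+1$, and fix
\[
\max\{\beta,\beta_\circ\}<\gamma<\gamma'<s_*.
\]

\smallskip\noindent\emph{Step 2: flatness at all scales.}
We claim that
\begin{equation}\label{doub}
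c\,(r/r')^\gamma\leq\frac{N(r)}{N(r')}\leq C\,(r/r')^{s/2}\qquad\text{for }0<r\leq r'\leq1.
\end{equation}
Set $u_r(x,t)=u(rx,r^{2s}t)/(rN(r))$. Suppose that the lower bound in \eqref{doub} holds for a given $r$ and all $r'\in[r,1]$. Then $N_{u_r}(1)=1$, $N_{u_r}(R)\leq CR^\gamma$ for $R\geq1$, and a fixed multiple of $u_r$ belongs to $\SSS_\gamma(C\eps_\circ r^{s_*-\gamma})$. If $s>\frac12$, then \eqref{lip} also gives $\partial_tu_r\leq o(1)\,r^{2s-1}$ in $\Q_2$. By Corollary~\ref{unif}:
\begin{equation}\label{flat}
\begin{gathered}
u_r\text{ satisfies \eqref{close} and \eqref{cone} for some }\kappa_r,e_r,v_r,\\
\text{with an error that is small if either $\eps_\circ$ or $r$ is small.}
\end{gathered}
\end{equation}
Comparing with \eqref{lip}, we see that $v_r\leq v_\circ+1$.

By \eqref{Wgrowth}, there is $\rho\in(0,1)$ such that all nonzero 1D solutions with speed at most $v_\circ+1$ satisfy
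\[
2\rho^\gamma\leq N_{u_\circ}(\rho)/N_{u_\circ}(1)\leq\tfrac12\rho^{s/2}.
\]
Fix this $\rho$, and then take $\eps_\circ$ small. By induction on $j$, using \eqref{flat} at $r=\rho^j$, we get $\rho^\gamma\leq N(\rho^{j+1})/N(\rho^j)\leq\rho^{s/2}$ for all $j\geq0$. This proves \eqref{doub}. In particular, \eqref{flat} holds for all $r\leq1$, and $\nabla_{x,t}u$ is continuous in $\Q_2$.

\smallskip\noindent\emph{Step 3: $C^{1,\tau}$ regularity.}
Let $g=\partial_\zeta u$, with $|\zeta|=1$. We construct nested intervals $[m_j,M_j]$, of length $2C_1\vartheta^{j\tau}$, such that
\begin{equation}\label{osc}
m_jh\leq g\leq M_jh\qquad\text{in }\Q_{\vartheta^j}.
\end{equation}
The constants $\vartheta$ and $\tau$ will satisfy $\vartheta^\tau\geq\frac12$ and $\tau\leq\gamma'-\gamma$. For $j=0$ we use \eqref{lip}.

Assume that \eqref{osc} holds up to $j$. Let $\eps$ be given by Corollary~\ref{pos2} for the exponent $\gamma'$ and a large $A$, and let $r=\eps\vartheta^j$. Define
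\[
\tilde h=\frac{h(rx,r^{2s}t)}{N(r)},\qquad\tilde w=\frac{(g-m_jh)(rx,r^{2s}t)}{(M_j-m_j)N(r)}.
\]
Both are directional derivatives of $u_r$, and $0\leq\tilde w\leq\tilde h$ in $\Q_{1/\eps}$. We check the other hypotheses of the corollary, with constants that do not depend on $\eps$, $\vartheta$, $\tau$, or $j$.
\begin{itemize}
\item If $R\geq1$ and $rR\leq1$, take the largest $i\leq j$ with $rR\leq\vartheta^i$. Then $|\tilde w|\leq\vartheta^{(i-j)\tau}\tilde h\leq2R^\tau\tilde h$ in $\Q_R$. If $rR>1$, we use instead $N(rR)\leq C(rR)^\beta$ and $N(r)\geq cr^\gamma$. In both cases, $|\tilde w|+|\tilde h|\leq CR^{\gamma'}$ in $\Q_R$.
\item By \eqref{eq}, the errors in the equations for the corresponding difference quotients are at most $C\eps_\circ r^{2s-\gamma-\tau}\leq C\eps_\circ$.
\item Let $x_1=2e_r$, and define $H$ with the direction $e_r$. By \eqref{flat} and \eqref{lip}, we have $\tilde h(x_1,0)\geq c$, and $u_r>0$ in $(H\cap B_{1/\eps})\times I$ if $\eps_\circ$ is small.
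\end{itemize}
These bounds determine $A$. One of $\tilde w$ and $\tilde h-\tilde w$ is at least $c/2$ at $(x_1,0)$; say the first. For $\delta=\delta(\eps)$ small, Corollary~\ref{pos2} applies to $\tilde w-\delta\tilde h$, and gives $\tilde w\geq\delta\tilde h$ in $\Q_\eps$. Hence \eqref{osc} holds for $j+1$ with
\[
m_{j+1}=m_j+\delta(M_j-m_j),\qquad M_{j+1}=M_j,\qquad\vartheta=\eps^2,\qquad\vartheta^\tau=1-\delta.
\]
The other case is symmetric. Taking $\delta$ smaller ensures the conditions on $\tau$.

Thus, at each free boundary point $z_\circ\in\Q_2$ there is a vector $\nu=(\nu_x,\nu_t)$, with $\nu_x\cdot e=1$, such that
\begin{equation}\label{normal}
|\nabla_{x,t}u-\nu h|\leq Cr^\tau h\qquad\text{in }\Q_r(z_\circ),\quad r\leq1.
\end{equation}
So $u$ is nondecreasing in $\Q_r(z_\circ)$ along every $\zeta$ with $\nu\cdot\zeta\geq Cr^\tau|\zeta|$, and the free boundary is differentiable at $z_\circ$ with normal $\nu$. Since $h$ does not vanish identically near any free boundary point, \eqref{normal} shows that $\nu$ is H\"older continuous in $z_\circ$. This proves the $C^{1,\tau}$ regularity, after decreasing $\tau$.

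\smallskip\noindent\emph{Step 4: sharp growth.}
Take a free boundary point in $\Q_1$ and move it to the origin. Let $e_*=\nu_x/|\nu_x|$. Let $v_*=\nu_t/|\nu_x|$ if $s=\frac12$, and $v_*=0$ otherwise. From now on, $\ell=x\cdot e_*+v_*t$, and $W$ is the corresponding profile. We prove that
\begin{equation}\label{sharp}
N(r)\asymp W(r)\qquad\text{for }r\leq1.
\end{equation}

If $s>\frac12$, we may assume that $\tau\leq2s-1$. Then the free boundary in $\Q_r$ lies in $\{|\ell|\leq Cr^{1+\tau}\}$. Let $O=\{u>0\}\cap\{\ell>0\}$ and $\tau'=\tau s/2$. Using \eqref{doub} at nearby free boundary points, and \eqref{Wgrowth}, we find for small $r$ that
\begin{equation}\label{strip}
h\leq Cr^{\tau'}N(r),\qquad W(\ell)\leq Cr^{\tau'}W(r)\qquad\text{in }\Q_r\setminus O.
\end{equation}

We next build barriers. Let $0\leq\chi\leq1$ be smooth, with $\chi=0$ in $\Q_{1/2}$ and $\chi=1$ outside $\Q_1$. Let $m=2+v_*$, and set
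\[
\Phi_r=\chi(x/r,t/r^{2s})+C_2\,\frac{\min\{W(\ell),W(mr)\}}{W(r)}.
\]
The minimum is a supersolution in $\{\ell>0\}$. In $\{0<\ell<mr\}$, applying $\PP$ to it gives $\LL(W(\ell)-W(mr))_+$, which is at least $cr^{-2s}W(r)$ by \eqref{K} and \eqref{Wgrowth}. Also, $\PP\chi\geq0$ outside $\Q_1$. So, for $C_2$ large,
\begin{gather*}
\PP\Phi_r\geq r^{-2s}\chi_{\Q_r}\ \text{ in }\{\ell>0\},\qquad\Phi_r\geq1\ \text{ outside }\Q_r,\\
\Phi_r\leq CW(\rho)/W(r)\ \text{ in }\Q_\rho\quad\text{for all }\rho\leq r.
\end{gather*}

Let $\eps>0$. By \eqref{flat} and \eqref{normal}, $(e_r,v_r)\to(e_*,v_*)$ as $r\to0$, at a uniform rate. Since the profiles depend continuously on the data, for $r_0\leq\eps$ small there is $a\asymp N(r_0)/W(r_0)$ such that
\[
|h-aW(\ell)|\leq\eps\,aW(r_0)\qquad\text{in }\Q_{r_0/\eps}.
\]
Take $\psi\in C_c^\infty(B_1)$ with $0\leq\psi\leq1$ and $\psi=1$ in $B_{1/2}$. For $|t|\leq r_0^{2s}$, define
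\[
w=\bigl(h/a-W(\ell)\bigr)\,\psi(\eps x/r_0).
\]
This function is continuous. By \eqref{doub} and \eqref{Wgrowth}, with $\eps'=C(\eps+\eps^{2s-\gamma})$,
\[
|w|\leq\eps'W(r_0)\quad\text{everywhere},\qquad|\PP w|\leq\eps'W(r_0)\,r_0^{-2s}\quad\text{in }O\cap\Q_{r_0}.
\]

Let $r_j=2^{-j}r_0$ and $b_j=\sup_{\Q_{r_j}}|w|/W(r_j)$. By \eqref{lip}, $N(r_j)\leq Ca(1+b_j)W(r_j)$. Hence \eqref{strip} gives
\[
|w|\leq d_j:=Cr_j^{\tau'}(1+b_j)W(r_j)\qquad\text{in }\Q_{r_j}\setminus O.
\]
Lemma~\ref{MP}(i) now yields, for every $j$,
\[
|w|\leq\eps'W(r_0)\,\Phi_{r_0}+d_j+\sum_{i<j}d_i\,\Phi_{r_{i+1}}.
\]
Evaluating this in $\Q_{r_j}$, we obtain
\[
b_j\leq C\eps'+C\sum_{i\leq j}r_i^{\tau'}(1+b_i)\leq C\eps'+Cr_0^{\tau'}\Bigl(1+\max_{i\leq j}b_i\Bigr).
\]
Fixing $\eps$ small, we conclude that $b_j\leq\frac12$ for all $j$. This proves \eqref{sharp}.

By \eqref{flat}, $\sup_{\Q_r}u\asymp rN(r)$. So \eqref{sharp} and \eqref{Wgrowth} give $\sup_{\Q_r}u\asymp U(r)$ and $N(r)\leq Cr^s$, at every free boundary point of $\Q_1$. Finally, we return to the original coordinates. If $s\leq\frac12$, the bound on $|\nabla u|+|\partial_tu|$ follows at once. If $s>\frac12$, then for each $|t|<1$ there is a free boundary point $(x',t)$ with $|x'|\leq|t|$. Thus $|\nabla u(x,t)|\leq C|x-x'|^s$, and \eqref{lip} gives the same bound for $\partial_tu$.
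\end{proof}

\section{Optimal regularity of solutions}\label{sec6}

We normalize $C_\circ=1$. The following bounds are known for more regular kernels; see \cite[Lemma 2.1]{BFR18}. We check that they only require the maximum principle.

\begin{lem}\label{semi}
If $u$ solves \eqref{ell} or \eqref{par}, then $|\nabla_{x,t}u|\leq C$, $\partial_tu\geq0$, and $D^2_{x,t}u\geq-C\,{\rm Id}$.
\end{lem}

\begin{proof}
Consider \eqref{ell}. Let $w\geq\varphi$ be a bounded continuous supersolution with $\liminf_{|x|\to\infty}w\geq0$. Then $w-u$ is a supersolution where it is negative. By Lemma~\ref{MP}(ii) it cannot have a negative minimum, so $w\geq u$. The choices $w=u(\cdot+\xi)+C|\xi|$ and $w=\frac12(u(\cdot+\xi)+u(\cdot-\xi))+C|\xi|^2$ give the result.

Consider \eqref{par}, and let $f=\LL\varphi\in C^2$. Comparison with translates of $u$ and with $\varphi+Ct$, through Lemma~\ref{MP}(i), gives the first two bounds. The same lemma gives $u\geq\varphi+tf-Ct^2$. Extend $u$ by $\varphi+tf$ for $t<0$. Then $\PP u\geq-Ct_-$ everywhere, and $\PP u\leq Ct_-$ in $\{t<0\}\cup\{u>\varphi\}$.

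For $\zeta=(\xi,k)$ with $0\leq k\leq1$, and for $t\geq-k$, let
\[
w=u(\cdot+\zeta)+u(\cdot-\zeta)-2u+C_1|\zeta|^2+C_1k\min\{t+k,2k\}.
\]
For $C_1$ large, $w\geq0$ at $t=-k$, and at contact points with $t\geq k$. The same holds at contact points with $0\leq t<k$, because there
\begin{align*}
u(x+\xi,t+k)&\geq u(x+\xi,k-t)\geq\varphi(x+\xi)+(k-t)f(x+\xi)-Ck^2,\\
u(x-\xi,t-k)&=\varphi(x-\xi)-(k-t)f(x-\xi).
\end{align*}
Hence $\PP w\geq0$ in $\{w<0\}$. Therefore $w\geq0$, which is the semiconvexity.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1}, \ref{cor2}, and \ref{cor3}]
Replace $u$ by $u-\varphi$. Then $\PP u\geq\LL\varphi$, with equality in $\{u>0\}$, and $\LL\varphi$ is Lipschitz. Move a free boundary point to the origin, and write $N=N_u$. Fix $\beta\in(s,s_*)$ and a large constant $A$. By Lemma~\ref{semi}, $N(r)\leq Cr^s$ for $r\geq1$.

\smallskip\noindent\emph{Case 1.}
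Assume that $N(r)\leq Ar^\beta$ for all $r>0$. Then $\sup_{\Q_r}u\leq Ar^{1+\beta}$.

\smallskip\noindent\emph{Case 2.}
Otherwise, since $N$ is nondecreasing, there is $r_1$ with $N(r_1)\geq Ar_1^\beta$ and $N(r)\leq2Ar^\beta$ for all $r\geq r_1$. Note that $r_1\leq(C/A)^{1/\beta}$. The function
\[
\tilde u(x,t)=\frac{u(r_1x,r_1^{2s}t)}{2Ar_1^{1+\beta}}
\]
satisfies $N_{\tilde u}(1)\geq\frac12$ and belongs to $\SSS_\beta(\eta)$, where $\eta\to0$ as $A\to\infty$. The rate depends only on $n,s,\beta,\lambda,\Lambda$ and on a lower bound for the time of the chosen point.

Suppose that Theorem~\ref{main}(a) applies. For $A$ large, it gives a 1D solution close to $\tilde u$ with $\kappa\geq c$, so that part (b) applies too. Hence the free boundary is $C^{1,\tau}$ near the origin, and (i) holds at all nearby free boundary points. Moreover, by \eqref{sharp}, $N(r)\leq CAr_1^{\beta-s}r^s$ for $r\leq r_1$.

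\smallskip
If Case~1 occurs for every $\beta$, we get (ii). By \eqref{Wgrowth}, (i) and (ii) exclude each other. This proves Corollary~\ref{cor1} and the last assertion of Corollary~\ref{cor2}.

Whenever Theorem~\ref{main}(a) applies, both cases give $N(r)\leq Cr^s$ for all $r$, uniformly over the free boundary points with $t\geq t_1/2$. Given $z\in\{u>0\}$ with $t\geq t_1$, let $d$ be the largest radius, up to a small constant depending on $t_1$, such that $\Q_d(z)\subset\{u>0\}$. Then $|\nabla u|\leq C(Rd)^s$ in $\Q_{Rd}(z)$ for $R\geq1$, and $|\PP\nabla u|\leq C$ in $\Q_d(z)$. Lemma~\ref{int}, rescaled and with $\alpha=s$, bounds the H\"older seminorm of $\nabla u$ in $\Q_{d/2}(z)$ independently of $d$. Together with $|\nabla u(z)|\leq Cd^s$, this gives the global estimate. When $s=\frac12$, the same argument applies to $\partial_tu$. This proves Corollary~\ref{cor3}.

Finally, let $s>\frac12$ with $\LL$ arbitrary, and suppose that (ii) fails. Then, for some $\beta$, Case~2 occurs along a sequence $A_k\to\infty$, and the rescalings $\tilde u_k$ converge to a global solution $\tilde u\not\equiv0$. If $\partial_t\tilde u\equiv0$, Lemma~\ref{limit} shows that Theorem~\ref{main}(b) applies to $\tilde u_k$ for large $k$, and the first alternative holds. Otherwise, by Lemma~\ref{ext}, for every $\eps>0$ there is $R$ such that $\tilde u>0$ in $\overline{\Q_R}\cap\{t\geq\eps R^{2s}\}$. The same is true of $\tilde u_k$ for large $k$, which is (iii).
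\end{proof}

\end{document}
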